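\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nr}{\mathrm{N}}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}

\title{Prime Geodesic Theorem for Arithmetic Three-Manifolds: Congruence Case}
\author{Claude}
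\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the prime geodesic theorem with exponent $29/19=3/2+1/38$ for every congruence lattice in $\PSL_2(\C)$ defined by a quaternion algebra over a number field with one complex place. The result is unconditional. In the co-compact case it improves Sarnak's exponent $5/3$. The proof turns stable orbital integrals into sums of Kloosterman sums, and estimates these by positivity and by the quadratic large sieve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a lattice $\Gamma<\PSL_2(\C)$. A loxodromic $\gamma\in\Gamma$ is conjugate to $\pm\mathrm{diag}(z,z^{-1})$ with $|z|>1$, and its norm is $\Nr(\gamma)=|z|^2$. Its centralizer is the product of an infinite cyclic group $\langle\gamma_0\rangle$ and a finite group of order $w(\gamma)$. Let $\pi_\Gamma(x)$ be the number of primitive loxodromic classes of norm at most $x$, and put
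$$ \Psi_\Gamma(x):=\sum_{[\gamma]:\ \Nr(\gamma)\le x}\frac{\log \Nr(\gamma_0)}{w(\gamma)}. $$
Sarnak \cite{Sa} deduced from the Selberg trace formula that
\begin{equation}\label{eq:Sarnak}
\Psi_\Gamma(x)=\frac{x^2}{2}+\sum_{1<s_j<2}\frac{x^{s_j}}{s_j}+O_\ep(x^{\frac53+\ep}),
\end{equation}
where the $s_j(2-s_j)$ are the small Laplace eigenvalues. The exponent $5/3$ is the counterpart of $3/4$ for surfaces: it is what one gets without any cancellation among the eigenvalues.

For surfaces, the exponent $3/4$ was lowered for $\PSL_2(\Z)$ by Iwaniec \cite{Iw}, Luo--Sarnak \cite{LS} and Soundararajan--Young \cite{SY}, among others. Koyama \cite{Ko98} and Tang--Wu--Yang--Yang \cite{TWYY} carried the exponent $7/10$ over to compact surfaces defined by quaternion algebras over $\Q$. Acosta Reche \cite{AR1,AR2,AR3} then treated all congruence subgroups of these algebras, with an exponent below $25/36$. In dimension three, most work concerns $\PSL_2(\Z[i])$. For this group Koyama \cite{Ko01} obtained $11/7$ assuming a mean Lindel\"of hypothesis for symmetric square $L$-functions. Unconditional results include $13/8$ in \cite{BCCFL} and the improvements of \cite{BF,BBCL}, the latter giving $67/42$ when combined with the Weyl bound. See Li--Qi \cite{LQ} for recent work on the mean Lindel\"of hypothesis and on other Bianchi groups. These groups all have cusps. It is suggested in \cite{TWYY} that matching orbital integrals should also apply to co-compact lattices of $\PSL_2(\C)$.

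Our purpose is to treat all congruence lattices at once, with an exponent smaller than Koyama's conditional one. Let $k$ be a number field with exactly one complex place $v_0$. Let $\B$ be a quaternion algebra over $k$ ramified at every real place, and let $\B^1$ be its group of elements of reduced norm one. For a compact open subgroup $K<\B^1(\A_{\rm fin})$ put
$$ \Gamma^1:=\B^1(k)\cap K,\qquad \Gamma:=\text{the image of }\Gamma^1\text{ in }\PSL_2(k_{v_0})=\PSL_2(\C). $$
The lattice $\Gamma$ is co-compact unless $k$ is imaginary quadratic and $\B=\mathrm{M}_2(k)$.

\begin{theorem}\label{thm:Main}
For every such $\Gamma$ and every $\ep>0$,
$$ \pi_\Gamma(x)=\mathrm{Li}(x^2)+O_{\Gamma,\ep}(x^{\frac{29}{19}+\ep}),\qquad \Psi_\Gamma(x)=\frac{x^2}{2}+O_{\Gamma,\ep}(x^{\frac{29}{19}+\ep}). $$
\end{theorem}

\begin{theorem}\label{thm:Short}
For every such $\Gamma$ and every $0<\eta<2/3$ there is $\delta>0$ such that, for $x^{\frac13+\eta}\le y\le x$,
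$$ \Psi_\Gamma(x+y)-\Psi_\Gamma(x)=\left(xy+\tfrac12y^2\right)\left(1+O_{\Gamma,\eta}(x^{-\delta})\right). $$
\end{theorem}

Here $29/19=1.526\ldots$, whereas $11/7=1.571\ldots$. Theorem \ref{thm:Short} is an analogue of a theorem of Bykovski\u{\i} \cite{By}, and for $\PSL_2(\Z[i])$ it is due to \cite{BBCL}.

When $[k:\Q]>2$, the split form of $\B$ defines no three-manifold, so matching alone does not reduce the problem to a known prime geodesic theorem. We work instead with the sum over traces, which \S3 writes in terms of stable orbital integrals. We decompose the cutoff into pieces of frequency $T$ and, as in \cite{SY}, use different arguments for large and small $T$.

For large $T$ we use Poisson summation and a sixth moment supplied by the quadratic large sieve (\S4). For surfaces, this sieve was used in \cite{AR3} through a zero density estimate. For small $T$ we follow the idea of \cite{Iw,LS} of comparing with the Kuznetsov formula (\S5). Two observations replace the mean Lindel\"of hypothesis. First, the positive test function needed for Cauchy's inequality has trace density supported in a thin ellipse. Its Fourier transform is therefore concentrated in a strip, and this saves a factor $T$ in the off-diagonal terms. Second, the remaining long sums can be moved back to the geometric side, where a fourth moment of quadratic $L$-functions suffices.

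The method does not reach the exponent $3/2$, and we claim nothing new for surfaces.

\smallskip\noindent\emph{Notation.} We may assume $-1\in K$. Fix a large finite set $S$ of places, containing the archimedean ones and those dividing $2\,\mathrm{disc}(k)$. We require that $\B$ splits outside $S$, that $K=K_S\times\prod_{v\notin S}\SL_2(\mathcal O_v)$, and that the ring $\vo$ of $S$-integers is principal. Put $S'=S-\{v_0\}$ and $k_S=\prod_{v\in S}k_v$. Absolute values are normalized, so that $|\xi|_{v_0}=|\xi|^2$, and $\|\xi\|:=\prod_{v\in S}|\xi|_v$. Let $\psi$ be the standard additive character of $k_S$, for which $\vo$ is a self-dual lattice. We write $\wh F(\xi)=\int F(n)\psi(\xi n)\,dn$ with the self-dual measure. A sum over $(c)$ runs over fixed generators of the non-zero ideals of $\vo$. Implied constants may depend on $\Gamma$ and $\ep$. The letters $\ep$ and $A$ denote small and large constants which may change from line to line.

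\section{A Matching of Local Orbital Integrals}

\subsection{Trace Densities}

Let $v$ be a place and let $G_v$ be $\B^1(k_v)$ or $\SL_2(k_v)$. The \emph{trace density} of $f\in C_c^\infty(G_v)$ is the function $F$ on $k_v$ with
$$ \int_{G_v}f(g)\Phi(\Tr\, g)\,dg=\int_{k_v}F(n)\Phi(n)\,dn\qquad\text{for all continuous }\Phi. $$
For $n\ne\pm2$ the value $F(n)$ is the integral of $f$ over the fibre $\Tr=n$. By the Weyl integration formula, it is a constant times $|n^2-4|_v^{1/2}$ times the stable orbital integral. For $0<\Re z<1/2$ we define $F_z$ by $\wh{F_z}(\xi)=|\xi|_v^z\wh F(\xi)$.

\begin{lemma}\label{lem:Local}
Let $v\in S'$ and let $F$ be the trace density of $f\in C_c^\infty(G_v)$.

\noindent (1) We have $\wh F(\xi)\ll(1+|\xi|_v)^{-3/2}$. In particular $F$ is continuous.

\noindent (2) The function $F$ is the trace density of some function in $C_c^\infty(\SL_2(k_v))$.

\noindent (3) For fixed $\sigma=\Re z\in(0,1/2)$ we have $F_z(n)\ll(1+|z|)^A(1+|n|_v)^{-1-\sigma}$.
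\end{lemma}
\begin{proof}
(1) We have $\wh F(\xi)=\int f(g)\psi(\xi\Tr\, g)\,dg$. The only critical points of the trace on the three-dimensional group $G_v$ are $\pm1$, and they are non-degenerate. Apply stationary phase.

(2) This is the transfer of stable orbital integrals to the split form. For finite $v$ it is proved in \cite[\S2]{AR2}, extending the matching of \cite{TWYY}. For real $v$ we shall only use the constant function on $\mathrm{SU}(2)$. It is matched by a multiple of the Euler--Poincar\'e function of $\SL_2(\R)$, whose orbital integrals are constant on regular elliptic classes and zero on hyperbolic ones \cite{La}. For the general case see \cite{LaL}.

(3) By (1), $F_z$ is bounded. Outside the support of $F$, Tate's local functional equation gives $F_z(n)=\gamma_v(z)\int F(y)|n-y|_v^{-1-z}dy$, where $\gamma_v$ grows polynomially on vertical lines.
\end{proof}

\subsection{The Complex Place}

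For $n=z+z^{-1}\in\C$ with $|z|\ge1$ put $\ell(n)=2\log|z|$. Thus $\ell(\Tr\,\gamma)=\log\Nr(\gamma)$. We recall the standard facts on the Harish-Chandra transform. For every even $g\in C_c^\infty(\R)$ there is a bi-$\mathrm{SU}(2)$-invariant $f_g\in C_c^\infty(\SL_2(\C))$ with trace density $g\circ\ell$. The value $f_g(\pm1)$ is a constant multiple of $g''(0)$. On a spherical vector with Laplace eigenvalue $1+t^2$, the function $f_g$ acts by a fixed positive multiple of
$$ h_g(t):=\int_\R g(r)e^{itr}dr. $$

The set $\{\ell\le r\}$ is an ellipse with semi-axes $2\cosh(r/2)$ and $2\sinh(r/2)$. Hence, for an absolute constant $c_0$ and $\xi=\xi_1+i\xi_2$,
\begin{equation}\label{eq:Ellipse}
\wh{g\circ\ell}(\xi)=c_0\int_0^\infty g'(r)\sinh r\,\frac{J_1(4\pi w)}{w}\,dr,\qquad w=2\sqrt{\xi_1^2\cosh^2\tfrac r2+\xi_2^2\sinh^2\tfrac r2}.
\end{equation}

Throughout the paper $L$ is large and
$$ N=e^{L/2},\qquad 1\le T\le N^{4/3},\qquad H=N/T. $$

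\begin{definition}
An even real function $g\in C_c^\infty(\R)$ is \emph{adapted} to $(L,T)$ if it is supported in $\big||r|-L\big|\ll1/T$ and $g^{(i)}\ll T^i$ for $i=0,1,2$.
\end{definition}

For such $g$, the function $g\circ\ell$ is supported in the annulus $\big||n|-N\big|\ll H$ and has gradient $O(1/H)$.

\begin{lemma}\label{lem:Arch}
(1) If $g$ is adapted, then $\wh{g\circ\ell}(\xi)\ll NH(1+N|\xi|)^{-1/2}(1+H|\xi|)^{-2}$.

\noindent (2) If $g$ is adapted, $\sigma=\Re z\in(0,1/2)$ is fixed and $d=\big||n|-N\big|$, then
$$ (g\circ\ell)_z(n)\ll(1+|z|)^AH(H+d)^{-1-2\sigma}(1+d/N)^{-1}. $$

\noindent (3) If $g$ is even and supported in $[-1/T,1/T]$ with $g'\ll T$, then
$$ \wh{g\circ\ell}(\xi)\ll T^{-1}(1+|\Re\xi|+|\xi|/T)^{-3/2}. $$
\end{lemma}
\begin{proof}
(1) On the support of $g$ we have $w\asymp\partial_rw\asymp N|\xi|$ and $\partial_r^2w\ll N|\xi|$. Moving the derivative in \eqref{eq:Ellipse} from $g$ to the kernel gives $O(NH(1+N|\xi|)^{-1/2})$. If $H|\xi|\ge1$, write $J_1(4\pi w)=w^{-1/2}\sum_\pm e^{\pm4\pi iw}b_\pm(w)$ with $b_\pm^{(i)}(w)\ll w^{-i}$, and integrate by parts in the other direction. Since $\int|g''|\ll T$, we get $O(N^2T(N|\xi|)^{-5/2})$, as claimed.

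(2) Put $F=g\circ\ell$. Then $F_z(n)=\gamma_{v_0}(z)\int_\C(F(n+y)-F(n))|y|^{-2-2z}dy$. The bound $\min(1,|y|/H)$ for the difference gives $O(H^{-2\sigma})$ for the integral. If $d/H$ is large, we instead integrate $|n-y|^{-2-2\sigma}$ over the annulus.

(3) For $0<r\le1/T$ we have $1+w\gg rT(1+|\xi_1|+|\xi|/T)$. Insert $J_1(4\pi w)/w\ll(1+w)^{-3/2}$ in \eqref{eq:Ellipse} and note that $\int_0^{1/T}Tr(rT)^{-3/2}dr=2/T$.
\end{proof}

\section{Stable Orbital Integrals}

\subsection{A Dirichlet Series}

For $n\in\vo$ let $\rho_c(n)$ be the number of $x\in(\vo/c)^\times$ with $x+\bar x\equiv n\pmod c$. Let $\lambda_c(n)=\sum_{(d)\mid c}\mu(d)\rho_{c/d}(n)$, and set
$$ \LL(s,n):=\sum_{(c)}\frac{\lambda_c(n)}{\|c\|^s},\qquad S(a,b;c):=\sum_{x\in(\vo/c)^\times}\psi\Big(\frac{ax+b\bar x}{c}\Big). $$
Up to a factor $\zeta^S(2s)$, the first is Zagier's series \cite{Za}. Weil's bound reads
\begin{equation}\label{eq:Weil}
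S(a,b;c)\ll\|c\|^{1/2+\ep}\|(a,b,c)\|^{1/2}.
\end{equation}
Call $n$ \emph{regular elliptic} if $n^2-4$ is not a square in $k$. In that case let $\chi_n$ be the quadratic character of $E_n=k(\sqrt{n^2-4})$.

\begin{lemma}\label{lem:Zagier}
(1) We have $\sum_{n\bmod c}\lambda_c(n)\psi(\pm mn/c)=S(m^2,1;c)$.

\noindent (2) We have $\sum_{(c)}|\lambda_c(n)|\,\|c\|^{-1-\ep}\ll1$ uniformly in $n$. For regular elliptic $n$,
$$ \LL(s,n)=L^S(s,\chi_n)\sum_{(d)}\frac{r_d(n)}{\|d\|^s},\qquad\sum_{(d)}\frac{|r_d(n)|}{\|d\|^{1/2+\ep}}\ll\|n^2-4\|^\ep. $$

\noindent (3) For $v\notin S$ and $n\ne\pm2$, the Euler factor $\LL_v(1,n)$ is the value at $n$ of the trace density of the characteristic function of $\SL_2(\mathcal O_v)$, taken for the measure $da\,dc\,dd/|c|_v$.
\end{lemma}
\begin{proof}
Let $p$ be a prime of $\vo$ with norm $q$, so that $\lambda_{p^j}=\rho_{p^j}-\rho_{p^{j-1}}$.

(1) By the Chinese remainder theorem we may take $c=p^j$, with an arbitrary primitive additive character. If $p\nmid m$, then $\rho_{p^{j-1}}$ contributes nothing, and $\rho_{p^j}$ contributes $S(m,m;c)=S(m^2,1;c)$. If $p\mid m$ and $j=1$, both sides are $-1$. If $p\mid m$ and $j\ge2$, both sides vanish. For the left side this holds because the sum of $\rho_{p^j}$ over the lifts of a class modulo $p^{j-1}$ is $q\rho_{p^{j-1}}$.

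(2) Since $q$ is odd, $\rho_{p^j}(n)$ counts the square roots of $n^2-4$ modulo $p^j$. So $\rho_{p^j}\le2q^{\lfloor j/2\rfloor}$, which gives the first claim. If $n^2-4$ has valuation $2a$ or $2a+1$, the same count gives, with $X=q^{-s}$,
$$ \LL_p(s,n)=(1-X^2)\Big(\sum_{0\le i<a}(qX^2)^i+\frac{(qX^2)^a}{1-\chi_n(p)X}\Big). $$
The second claim follows.

(3) The fibre measure is $da\,dc/|c|_v$, on the set where $a,c\in\mathcal O_v$ and $c\mid a(n-a)-1$. Its mass is $(1-q^{-1})\sum_j\rho_{p^j}(n)q^{-j}=\LL_v(1,n)$.
\end{proof}

\begin{lemma}\label{lem:Mult}
Define the height of $n\in\vo$ to be $\prod_{v\in S}\max(1,|n|_v)$. For $Y\ge2$ and any quadratic extension $E/k$, the number of $n$ of height at most $Y$ with $E_n=E$ is $O(Y^\ep)$, uniformly in $E$.
\end{lemma}
\begin{proof}
Write $n=u+u^{-1}$. Then $u\in E$ is a unit outside the places above $S$, with logarithmic height $O(\log Y)$. Modulo boundedly many roots of unity, such units form a lattice of rank less than $2|S|$. By Northcott's theorem, its non-zero vectors have length bounded below independently of $E$.
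\end{proof}

\subsection{The Counting Function}

Let $F'$ be the trace density on $\prod_{v\in S'}k_v$ of the characteristic function of $K_S\times\prod_{v\text{ real}}\B^1(k_v)$. It is a finite sum of products of functions as in Lemma \ref{lem:Local}.

Suppose that $n\in\vo$, $F'(n)\ne0$ and $\ell(n)>0$. Then $n$ is regular elliptic. Otherwise $n=u+u^{-1}$ with $u\in k$ and $|u|_v=1$ for all $v\ne v_0$, and the product formula would force $\ell(n)=0$. For these $n$ we put
$$ a(n):=F'(n)\LL(1,n)\ll(2+|n|)^\ep, $$
and we put $a(n)=0$ for all other $n$.

The next formula is of the type studied in \cite{FLN,AG}. The unstable part is removed as in \cite{LaL,AR2}.

\begin{proposition}\label{prop:Mass}
There is a constant $C=C(\Gamma)>0$ such that
$$ \Psi_\Gamma(x)=C\sum_{n\in\vo,\ \ell(n)\le\log x}e^{\ell(n)}a(n)+O(x^{1+\ep}). $$
\end{proposition}
\begin{proof}
For $\ell(n)>0$ let $\mathfrak m(n)$ be the sum of $\mathrm{Vol}(\Gamma^1_\gamma\backslash\C^\times)$ over the classes $[\gamma]$ of $\Gamma^1$ with trace $n$. Here we identify the centralizer of $\gamma$ in $\SL_2(\C)$ with $\C^\times$. Then $\Psi_\Gamma(x)$ is a constant multiple of $\sum_{\ell(n)\le\log x}\mathfrak m(n)$. As above, only regular elliptic $n\in\vo$ occur.

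Fix such an $n$, and let $X_n\subset\B^1$ be the variety $\Tr=n$. If $X_n(k)$ is empty, then $E_n$ fails to embed in $\B$ at some place, and $\mathfrak m(n)=a(n)=0$. Otherwise $X_n\simeq\mathbf T\backslash\B^1$, where $\mathbf T$ is the norm one torus of $E_n$. Let $\varphi$ be the product of $\mathbf 1_K$, of the function $1$ at the real places, and of a non-negative test function $\varphi_0$ at $v_0$. Unfolding gives
\begin{equation}\label{eq:Unfold}
\int_{\B^1(k)\backslash\B^1(\A)}\sum_{\gamma\in X_n(k)}\varphi(g^{-1}\gamma g)\,dg=\mathrm{Vol}(\mathbf T(k)\backslash\mathbf T(\A))\sum_{\gamma\in X_n(k)/\B^1(k)}\int_{\mathbf T(\A)\backslash\B^1(\A)}\varphi(g^{-1}\gamma g)\,dg.
\end{equation}
By strong approximation, the left side is a constant times $\mathfrak m(n)$ times the orbital integral of $\varphi_0$.

We use Tamagawa measures \cite{We}. The volume on the right is then $2$. Up to a constant depending only on $k$, the quotient measure is $L^S(1,\chi_n)$ times the product of the local fibre measures, with convergence factors $L_v(1,\chi_n)^{-1}$ for $v\notin S$. By Lemma \ref{lem:Zagier} (3), the integral of $\varphi$ over all of $X_n(\A)$ is a constant times $a(n)|n^2-4|$ times the orbital integral of $\varphi_0$.

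Let $\nu$ be the reduced norm. The $\B^1(\A)$-orbits in $X_n(\A)$ are indexed by $\bigoplus_v\nu(\B_v^\times)/\Nr(E_{n,v}^\times)$, and the rational classes by $\nu(\B^\times)/\Nr(E_n^\times)$. By the norm theorems of Hasse and Hasse--Schilling and by class field theory, the rational classes correspond bijectively to the adelic orbits $(b_v)$ with $\prod_v\chi_{n,v}(b_v)=1$.

Suppose that $E_n$ ramifies at some $v\notin S$. Conjugate by an element of $\GL_2(\mathcal O_v)$ whose determinant is not a local norm. This preserves $\varphi$ and the measure, and changes the sign of the product. Hence the sum in \eqref{eq:Unfold} is exactly half of the integral over $X_n(\A)$, and
$$ \mathfrak m(n)=C'|n^2-4|\,a(n) $$
with $C'$ independent of $n$. If $E_n$ is unramified outside $S$, positivity still gives $\mathfrak m(n)\le2C'|n^2-4|a(n)$. There are finitely many such fields, so these $n$ contribute $O(x^{1+\ep})$ by Lemma \ref{lem:Mult}. Finally $|n^2-4|=e^{\ell(n)}+O(1)$, and the sum has $O(x)$ non-zero terms.
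\end{proof}

By linearity, we assume in \S\S4--5 that $F'$ is a product. For $g$ adapted to $(L,T)$ put $F=(g\circ\ell)\otimes F'$ and
$$ W(g):=\sum_{n\in\vo}a(n)g(\ell(n))-\frac{\wh F(0)}{\zeta^S(2)}. $$
Note that $\wh F(0)$ is a fixed multiple of $\int_0^\infty g(r)\cosh r\,dr\ll NH$.

\section{Poisson Summation and the Large Sieve}

\subsection{Lattice Points}

For a tuple $R=(R_v)_{v\in S}$ of positive numbers write $\|R\|=\prod R_v$.

\begin{lemma}\label{lem:Lattice}
Let $0\ne c\in\vo$ and $P=\|c\|\,\|R\|$. The number of non-zero $\xi\in c^{-1}\vo$ with $|\xi|_v\le R_v$ for all $v\in S$ is $O(P)$. For $0<\theta\le1$, the number of those which also satisfy $|\Re\xi_{v_0}|\le\theta R_{v_0}^{1/2}$ is $O(\theta P+P^{1/2})$.
\end{lemma}
\begin{proof}
Every non-zero $\xi\in c^{-1}\vo$ has $\|\xi\|\ge\|c\|^{-1}$. So there are no such points if $P<1$. Applied to differences, the same inequality shows that the $v_0$-components of the points are at Euclidean distance $\gg(R_{v_0}/P)^{1/2}$ from each other. Both bounds follow by packing discs.
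\end{proof}

Let the $R_v$ now run over the integer powers of $2$, and write $\xi\sim R$ if $R_v/2<|\xi|_v\le R_v$ for all $v\in S$. Define
$$ \D_\beta(\Phi):=\sum_R\|R\|^\beta\sup_{\xi\sim R}|\Phi(\xi)|. $$
For non-zero $c,b\in\vo$, Lemma \ref{lem:Lattice} gives
\begin{equation}\label{eq:Dyadic}
\sum_{m\ne0}|\Phi(m/c)|\ll\|c\|\,\D_1(\Phi),\qquad\sum_{c'\ne0}\frac{|\Phi(b/c')|}{\|c'\|^{1+\beta}}\ll\|b\|^{-\beta}\D_\beta(\Phi).
\end{equation}
By Lemmas \ref{lem:Local} (1) and \ref{lem:Arch} (1),
\begin{equation}\label{eq:DF}
\D_\beta(\wh F)\ll NH^{1-2\beta}T^{-1/2}\qquad(1/4<\beta\le1).
\end{equation}
In particular $\D_1(\wh F)\ll T^{1/2}$. Poisson summation applied to a non-negative majorant of the same shape as $F$ gives
\begin{equation}\label{eq:Count}
\#\{n\in\vo:\ F'(n)\ne0,\ |\ell(n)-L|\ll1/T\}\ll NH+T^{1/2}\ll NH.
\end{equation}

Fix a smooth function $\omega:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Its Mellin transform $\Omega$ decays rapidly on vertical lines, and its only pole is a simple one at $0$, with residue $1$. For $1\le V\le N^{30}$ let
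$$ \LL_V(s,n):=\sum_{(c)}\frac{\lambda_c(n)}{\|c\|^s}\,\omega\Big(\frac{\|c\|}{V}\Big). $$
We apply Poisson summation modulo $c$. By Lemma \ref{lem:Zagier} (1) and $S(0,1;c)=\mu(c)$,
\begin{equation}\label{eq:Poisson}
\sum_{n\in\vo}F(n)\LL_V(1,n)=\frac{\wh F(0)}{\zeta^S(2)}+O\Big(\frac{NH}{V}\Big)+\sum_{(c)}\omega\Big(\frac{\|c\|}{V}\Big)\sum_{m\ne0}\frac{S(m^2,1;c)}{\|c\|^2}\wh F\Big(\frac mc\Big).
\end{equation}

\subsection{Moments}

Let $\mathcal X(X)$ be the set of quadratic Hecke characters of $k$ whose conductor has norm at most $X$. We use the following form of the Goldmakher--Louvel extension \cite{GL} of Heath-Brown's large sieve \cite{HB}:
\begin{equation}\label{eq:LS}
\sum_{\chi\in\mathcal X(X)}\Big|\sum_{(b):\ \|b\|\le U}\alpha_b\chi(b)\Big|^2\ll(XU)^\ep(X+U)\,U\max|\alpha_b|^2.
\end{equation}
In \cite{GL} the inequality is stated for a quadratic Hecke family and square-free $b$. We take $S$ to contain the bad places of such a family. Every quadratic character is then a member of the family times one of finitely many characters unramified outside $S$. General $b$ are handled by writing $b=b_1b_2^2$ and using the triangle inequality.

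\begin{lemma}\label{lem:Moments}
Let $n$ run over the regular elliptic elements of $\vo$ of height at most $Y$, where $Y\ge2$.

\noindent (1) For fixed $\Re s\in(1/2,1)$ we have $\sum_n|\LL(s,n)|^4\ll(1+|s|)^AY^{2+\ep}$.

\noindent (2) For a fixed integer $j\ge1$ and $1\le V\le Y^A$ we have
$$ \Big(\sum_n|\LL(1,n)-\LL_V(1,n)|^{2j}\Big)^{1/2j}\ll Y^\ep\big(1+Y^{1/j}V^{-1/2}\big). $$
\end{lemma}
\begin{proof}
We have $\chi_n\in\mathcal X(X)$ with $X\ll Y^2$, and each character occurs $O(Y^\ep)$ times by Lemma \ref{lem:Mult}. Applying \eqref{eq:LS} to a $j$-th power gives, for $|\alpha_b|\le1$,
\begin{equation}\label{eq:LSj}
\sum_{\chi\in\mathcal X(X)}\Big|\sum_{(b):\ \|b\|\le U}\alpha_b\chi(b)\Big|^{2j}\ll(XU)^\ep(X+U^j)U^j.
\end{equation}

(1) The approximate functional equation of $L(s,\chi)$ has length at most $X^{1/2+\ep}(1+|s|)^A$. Separate the conductor by Mellin inversion and apply \eqref{eq:LSj} with $j=2$ to dyadic pieces. As in \cite[Theorem 2]{HB}, this gives $\sum_\chi|L(s,\chi)|^4\ll(1+|s|)^AX^{1+\ep}$. Now use Lemma \ref{lem:Zagier} (2).

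(2) Put $A_\chi(u)=\sum_{\|b\|\le u}\chi(b)$. By Lemma \ref{lem:Zagier} (2) and partial summation,
\begin{align*}
\LL(1,n)-\LL_V(1,n)&\ll\sum_{(d)}\frac{|r_d(n)|}{\|d\|}\int_{V/\|d\|}^\infty|A_{\chi_n}(u)|\frac{du}{u^2}\\
&\ll Y^\ep\int_1^\infty\min\big(1,(u/V)^{1/2}\big)|A_{\chi_n}(u)|\frac{du}{u^2}.
\end{align*}
Landau's bound $A_\chi(u)\ll X^Au^{1-1/[k:\Q]}$ lets us truncate the integral at a fixed power of $Y$. By \eqref{eq:LSj}, the $\ell^{2j}$-norm of $A_\chi(u)$ over $\mathcal X(X)$ is $\ll(Xu)^\ep(X^{1/2j}u^{1/2}+u)$. Minkowski's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:Large}
Let $g$ be adapted to $(L,T)$, let $j\ge1$ be fixed, and let $1\le V\le N^{30}$. Then
$$ W(g)\ll N^\ep\Big((VT)^{1/2}+NH/V+(NH)^{1-\frac1{2j}}\big(1+N^{2/j}V^{-1/2}\big)\Big). $$
\end{proposition}
\begin{proof}
By \eqref{eq:Weil}, \eqref{eq:Dyadic} and \eqref{eq:DF}, the last term of \eqref{eq:Poisson} is $O(V^{1/2+\ep}T^{1/2})$. To replace $\LL_V$ by $\LL$, apply H\"older's inequality with \eqref{eq:Count} and Lemma \ref{lem:Moments} (2) for $Y\asymp N^2$.
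\end{proof}

\section{Sums of Kloosterman Sums}

\subsection{An Averaged Kuznetsov Formula}

Let $G=\SL_2(k_S)$ and $\Lambda=\SL_2(\vo)$. Write
$$ \mathbf n(u)=\begin{pmatrix}1&u\\&1\end{pmatrix},\quad\mathbf w(C)=\begin{pmatrix}&-C^{-1}\\C&\end{pmatrix},\quad\mathbf t_m=\begin{pmatrix}m^{-1}&\\&m\end{pmatrix},\quad\mathbf d_y=\begin{pmatrix}y&\\&1\end{pmatrix}. $$
The element $\mathbf n(u)\mathbf w(C)\mathbf n(u')$ has trace $C(u+u')$, and the Haar measure in these coordinates is $\|C\|\,dC\,du\,du'$.

Let $f\in C_c^\infty(G)$ be a product function with trace density $\Phi$. For $y\in k_S^\times$ put $f^y(g)=f(\mathbf d_y^{-1}g\mathbf d_y)$. For $m,m'$ among our fixed generators, define
\begin{align*}
I_f(m,m')&:=\|mm'\|\iint_{(k_S/\vo)^2}\sum_{\gamma\in\Lambda}f\big(\mathbf t_m^{-1}\mathbf n(-x)\gamma\,\mathbf n(x')\mathbf t_{m'}\big)\psi(m'^2x'-m^2x)\,dx\,dx',\\
\K_\Phi(m,m')&:=\|mm'\|\sum_{0\ne c\in\vo}\frac{S(m^2,m'^2;c)}{\|c\|^2}\,\wh\Phi\Big(\frac{mm'}{c}\Big).
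\end{align*}
The fact that a Fourier transform links Kloosterman integrals with orbital integrals goes back to Rudnick \cite{Ru}; see also \cite{Sk}. We need it in the following form.

\begin{lemma}\label{lem:Kuz}
We have, with absolute convergence,
$$ \int_{k_S^\times}I_{f^y}(m,m')\frac{dy}{\|y\|}=\delta_{m,m'}\big(f(1)+f(-1)\big)+\K_\Phi(m,m'). $$
\end{lemma}
\begin{proof}
An upper triangular $\gamma$ with diagonal $(u,u^{-1})$ contributes only if $m^2u^2=m'^2$. This forces $m=m'$ and $u=\pm1$. Any other $\gamma$ equals $\mathbf n(a/c)\mathbf w(c)\mathbf n(d/c)$ with $ad\equiv1\pmod c$. Unfolding and using $\mathbf n(x)\mathbf t_m=\mathbf t_m\mathbf n(m^2x)$, we find
$$ I_f(m,m')=\delta_{m,m'}\sum_\pm\int f(\pm\mathbf n(u))\psi(u)\,du+\frac1{\|mm'\|}\sum_{c\ne0}S(m^2,m'^2;c)\,\mathcal O_f\Big(\frac c{mm'}\Big), $$
where $\mathcal O_f(C)=\iint f(\mathbf n(u)\mathbf w(C)\mathbf n(u'))\psi(u+u')\,du\,du'$.

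For $f^y$ the first integral becomes $\|y\|\int f(\pm\mathbf n(u))\psi(yu)\,du$. By Fourier inversion, its integral against $dy/\|y\|$ is $f(\pm1)$. For the second term, the substitution $C=y/\xi$ gives
\begin{equation}\label{eq:Fourier}
\int\mathcal O_{f^y}(\xi^{-1})\frac{dy}{\|y\|}=\|\xi\|^2\int\Big(\iint f(\mathbf n(u)\mathbf w(C)\mathbf n(u'))\psi(\xi C(u+u'))\,du\,du'\Big)\|C\|\,dC=\|\xi\|^2\wh\Phi(\xi).
\end{equation}

It remains to justify exchanging the sum over $c$ with the integral. The bottom row $(C,Cu')$ stays in a compact set, and $\|C\|\,dC\,du'$ is the additive measure on bottom rows. The $u$-integral is uniformly $\ll\prod_v(1+|C\xi|_v)^{-2}$. So with absolute values around $\mathcal O_{f^y}$, the left side of \eqref{eq:Fourier} is $\ll\|\xi\|^2\prod_v(1+|\xi|_v)^{-1}$. The sum over $c$ then converges by \eqref{eq:Weil} and \eqref{eq:Dyadic}.
\end{proof}

\subsection{Positivity}

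Fix an even non-negative $\phi_0\in C_c^\infty((-\frac12,\frac12))$ of integral $1$. Put $\phi=\phi_0*\phi_0$ and $\phi_T(r)=T\phi(Tr)$, and set
$$ g^+:=T^{-1}(\phi_T+\phi_{2T}),\qquad Z:=1+N^{7/16}/T,\qquad\Sigma:=\R\cup i[-\tfrac7{32},\tfrac7{32}]. $$
Then $h_{g^+}\ge0$ on $\Sigma$.

\begin{definition}
A function $g$ adapted to $(L,T)$ is \emph{admissible} if $|h_g|\ll Zh_{g^+}$ on $\Sigma$.
\end{definition}

In the next two lemmas $U\ge1$, and the $\alpha_m$ are real numbers indexed by our generators. They are supported on $U\le\|m\|<2U$ and satisfy $|\alpha_m|\le1/U$.

\begin{lemma}\label{lem:Square}
Let $f^+=f_{g^+}\otimes\bigotimes_{v\in S'}f_v^+$ with fixed $f_v^+\in C_c^\infty(\SL_2(k_v))$. Then
$$ \sum_{m,m'}\alpha_m\alpha_{m'}\int I_{(f^+)^y}(m,m')\frac{dy}{\|y\|}\ll U^\ep\Big(\frac{T^2}{U}+\frac UT\Big). $$
\end{lemma}
\begin{proof}
Let $\Phi$ be the trace density of $f^+$. Since $f^+(\pm1)\ll T^2$, the diagonal term of Lemma \ref{lem:Kuz} contributes $O(T^2/U)$.

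Put $b=mm'$ and note that $(m^2,m'^2,c)$ divides $(b,c)$. By \eqref{eq:Weil} and the divisor bound, the other terms contribute
$$ \ll U^\ep\sum_{(b):\ \|b\|\le4U^2}\ \sum_{c\ne0}\frac{\|(b,c)\|^{1/2}}{\|c\|^{3/2-\ep}}\Big|\wh\Phi\Big(\frac bc\Big)\Big|\ll U^{4\ep}\sum_{(c)}\frac1{\|c\|^{3/2-\ep}}\sum_{\substack{0\ne\xi\in c^{-1}\vo\\\|c\xi\|\le4U^2}}|\wh\Phi(\xi)|. $$
In the second step we removed the common divisor $d$ of $b$ and $c$, at the cost of $\sum_{\|d\|\le4U^2}\|d\|^{-1+\ep}$, and moved the units from $c$ to $b$.

Restrict to $\xi\sim R$ and $1+|\Re\xi_{v_0}|\asymp P$, where $P\ge1$ is dyadic, and write $r=R_{v_0}^{1/2}$. Then $\|c\|\ll U^2/\|R\|$. Apply Lemma \ref{lem:Lattice} with $\theta\asymp\min(1,P/r)$. Without the factor $|\wh\Phi|$, the double sum is
$$ \ll\sum_{(c):\ \|c\|\ll U^2/\|R\|}\frac{\theta\|c\|\,\|R\|+(\|c\|\,\|R\|)^{1/2}}{\|c\|^{3/2-\ep}}\ll U^{2\ep}\|R\|^{1/2-\ep}(\theta U+1). $$
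By Lemmas \ref{lem:Local} (1) and \ref{lem:Arch} (3),
$$ \wh\Phi(\xi)\ll T^{-1}(P+r/T)^{-3/2}\prod_{v\in S'}(1+R_v)^{-3/2}. $$
The sums over $R_v$ for $v\in S'$ converge, and we are left with
$$ \frac1T\sum_{r,P}r^{-2\ep}\,\frac{U\min(r,P)+r}{(P+r/T)^{3/2}}\ll\frac UT+1. $$
Finally $1\le T^2/U+U/T$.
\end{proof}

\begin{lemma}\label{lem:Cauchy}
If $g$ is admissible, then
$$ \sum_m\alpha_m\K_F(m,1)\ll ZU^\ep\big(T^2U^{-1/2}+T^{1/2}U^{1/2}\big). $$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:Local} (2), $F$ is the trace density of a product function $f_g\otimes f'$ on $G$. By the Dixmier--Malliavin theorem \cite{DM}, $f'$ is a finite sum of convolutions $f_1*f_2^*$ of fixed product functions. It suffices to treat one of them. So let
$$ f=f_g\otimes(f_1*f_2^*),\qquad f_i^+=f_{g^+}\otimes(f_i*f_i^*). $$

Let $\varrho$ be the regular representation of $G$ on the functions of mean zero in $L^2(\Lambda\backslash G)$. We use the Blomer--Brumley bound \cite{BB}: the local exponents of a unitary cuspidal representation of $\GL_2$ over a number field have real part at most $7/64$ in absolute value. The continuous spectrum is tempered, and the residual spectrum consists of the constants. Hence the parameters $t$ of the $\mathrm{SU}(2)$-fixed vectors of $\varrho$ at $v_0$ lie in $\Sigma$. The same holds after twisting $\varrho$ by $\mathbf d_y$, because this automorphism is inner at $v_0$.

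The operators at $v_0$ commute with those at $S'$. The spectral theorem, admissibility and Cauchy's inequality therefore give
$$ |\langle\varrho(f^y)\mathbf u,\mathbf v\rangle|\ll Z\,\langle\varrho((f_2^+)^y)\mathbf u,\mathbf u\rangle^{1/2}\langle\varrho((f_1^+)^y)\mathbf v,\mathbf v\rangle^{1/2}, $$
uniformly in $y$ and in the vectors $\mathbf u,\mathbf v$. All three operators have continuous kernels. By approximation, the inequality extends to compactly supported measures $\mathbf u,\mathbf v$ of total mass zero.

The measure $\|m\|\psi(m^2x)\,dx$ on $\{\Lambda\mathbf n(x)\mathbf t_m\}$ has total mass zero. We obtain
$$ \Big|\sum_m\alpha_mI_{f^y}(m,1)\Big|\ll Z\,I_{(f_2^+)^y}(1,1)^{1/2}\Big(\sum_{m,m'}\alpha_m\alpha_{m'}I_{(f_1^+)^y}(m,m')\Big)^{1/2}. $$
Integrate over $y$, and apply Cauchy's inequality and Lemmas \ref{lem:Kuz} and \ref{lem:Square}. There is no diagonal term on the left, since $g''(0)=0$. The right side is $\ll ZU^\ep\,T\,(T^2/U+U/T)^{1/2}$.
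\end{proof}

\subsection{The Bound for Small Frequencies}

\begin{proposition}\label{prop:Small}
If $g$ is admissible and $T\le N$, then
$$ W(g)\ll N^\ep Z^{1/2}\big(N^{1/2}T^{3/4}+N^{3/4}T^{3/8}\big). $$
\end{proposition}
\begin{proof}
Take $V=N^{30}$. For regular elliptic $n$ and $\Re s>1/2$, Mellin inversion and a contour shift give
\begin{equation}\label{eq:Mellin}
\LL_V(s,n)=\frac1{2\pi i}\int_{(\ep)}\Omega(w)V^w\LL(s+w,n)\,dw.
\end{equation}
For $s=1$ we move to $\Re w=-1/3$ and use Lemma \ref{lem:Moments} (1). This shows that $W(g)$ equals the last term of \eqref{eq:Poisson} up to $O(1)$. Let $1\le M\le N^{3/2}$. Split that term as $W_1+W_2$ by inserting the weights $\omega(\|m\|/M)$ and $1-\omega(\|m\|/M)$.

\emph{The sum $W_1$.} We move the units from $m$ to $c$. For $\|c\|\ge V$ we have $\|c\|^{-3/2+\ep}\le V^{-1/7}\|c\|^{-4/3}$. So by \eqref{eq:Dyadic} and \eqref{eq:DF} with $\beta=1/3$, removing the factor $\omega(\|c\|/V)$ costs $O(1)$. Hence
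$$ W_1=\sum_{(m)}\frac{\omega(\|m\|/M)}{\|m\|}\K_F(m,1)+O(1). $$
Consider a block $U\le\|m\|<2U$ with $U\le2M$. By \eqref{eq:Weil}, \eqref{eq:Dyadic} and \eqref{eq:DF} with $\beta=1/2-\ep$, it is $O(N^{1+\ep}T^{-1/2}U^{1/2})$. Lemma \ref{lem:Cauchy} gives a second bound. Since $\min(a,b+c)\le(ab)^{1/2}+c$, we get
\begin{equation}\label{eq:W1}
W_1\ll N^\ep\big(Z^{1/2}N^{1/2}T^{3/4}+ZT^{1/2}M^{1/2}\big).
\end{equation}

\emph{The sum $W_2$.} Let $F_z$ be the product over $v\in S$ of the functions defined in \S2.1, so that $\wh{F_z}(\xi)=\|\xi\|^z\wh F(\xi)$. For $0<\sigma<1/2$ we have $1-\omega(t)=-\frac1{2\pi i}\int_{(\sigma)}\Omega(-z)t^zdz$. Write $\|m\|^z=\|c\|^z\|m/c\|^z$ and reverse the Poisson summation. This is allowed because, for fixed $g$, both $F_z$ and $\wh{F_z}$ decay at each place like a power with exponent less than $-1$. We obtain
$$ W_2=-\frac1{2\pi i}\int_{(\sigma)}\Omega(-z)M^{-z}\sum_{n\in\vo}F_z(n)\LL_V(1-z,n)\,dz. $$

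If $n$ is not regular elliptic, then $n=u+u^{-1}$ with $u\in\vo^\times$. For these terms we move the line to $\sigma=\ep$. There $\LL_V(1-z,n)\ll N^\ep$ by Lemma \ref{lem:Zagier} (2), and
$$ F_z(n)\ll(1+|z|)^A\prod_{v\in S'}\max(|u|_v,|u|_v^{-1})^{-1}. $$
By Dirichlet's unit theorem the sum over $u$ converges. So these terms contribute $O(N^\ep)$.

For the remaining terms take $\sigma=1/2-\ep$ and insert \eqref{eq:Mellin}. Decompose dyadically according to
$$ H+\big||n_{v_0}|-N\big|\asymp\Delta,\qquad1+|n|_v\asymp Y_v\quad(v\in S'), $$
and put $Y'=\prod_{v\in S'}Y_v$. Since $\Delta\ge H\ge1$, such a region contains $O(\Delta(N+\Delta)Y')$ elements of $\vo$, all of height $O((N+\Delta)^2Y')$. We use Lemmas \ref{lem:Local} (3) and \ref{lem:Arch} (2), H\"older's inequality and Lemma \ref{lem:Moments} (1). The region contributes
$$ \ll N^\ep M^{-\sigma}\cdot\frac{HN}{\Delta^{1+2\sigma}(N+\Delta)Y'^{\,1+\sigma}}\cdot\big(\Delta(N+\Delta)Y'\big)^{3/4}\big((N+\Delta)^2Y'\big)^{1/2+\ep}. $$
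This decreases geometrically in $\Delta$ and in each $Y_v$. The sum is therefore dominated by the term $\Delta=H$, $Y'=1$, and
\begin{equation}\label{eq:W2}
W_2\ll N^{7/4+\ep}H^{-1/4}M^{-1/2}=N^{3/2+\ep}T^{1/4}M^{-1/2}.
\end{equation}
We conclude by taking $M=N^{3/2}T^{-1/4}Z^{-1}$ in \eqref{eq:W1} and \eqref{eq:W2}.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We first show that
\begin{equation}\label{eq:Key}
W(g)\ll N^{\frac{20}{19}+\ep}\qquad\text{for admissible }g\text{ and }1\le T\le N.
\end{equation}
If $T\le N^{7/16}$, then $Z\ll N^{7/16}/T$, and Proposition \ref{prop:Small} gives $O(N^{31/32+\ep})$. If $N^{7/16}\le T\le N^{14/19}$, then $Z\ll1$, and it gives $O(N^{20/19+\ep}+N^{39/38+\ep})$. If $T\ge N^{14/19}$, we apply Proposition \ref{prop:Large} with $j=3$ and $V=N^{7/3}T^{-4/3}$. It gives
$$ W(g)\ll N^\ep\big(N^{7/6}T^{-1/6}+(N^2/T)^{5/6}\big)\ll N^\ep\big(N^{119/114}+N^{20/19}\big). $$
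This proves \eqref{eq:Key}.

Next we decompose the cutoff. Let $\mathbf 1_L$ be the characteristic function of $[-L,L]$, and let $T_1\in(N/2,N]$ be a power of $2$. Put
$$ g_0=(\mathbf 1_L-\mathbf 1_{L-1})*\phi_1,\qquad g_{L,T}=\mathbf 1_L*(\phi_{2T}-\phi_T). $$
Then
$$ (\mathbf 1_L-\mathbf 1_{L-1})*\phi_{T_1}=g_0+\sum_{T=2^i<T_1}(g_{L,T}-g_{L-1,T}). $$
The function $g_0$ is adapted to $(L,1)$, and $g_{L,T}$ is adapted to $(L,T)$. We check that they are admissible. We have
$$ h_{g_{L,T}}(t)=\frac{2\sin Lt}{t}\Big(h_\phi\Big(\frac t{2T}\Big)-h_\phi\Big(\frac tT\Big)\Big), $$
where $h_\phi\ge0$ on $\R$, $h_\phi\ge1$ on $i\R$, and $h_\phi(t)=1+O(t^2)$ near $0$. For real $t$ with $|t|\gg T$, this is clearly $O(h_{g^+}(t))$. For real $t$ with $|t|/T$ small, it is $O(|t|/T^2)$, while $h_{g^+}(t)\asymp1/T$. On the imaginary part of $\Sigma$ it is $O(e^{7L/32}T^{-2})=O(Z/T)$, while $h_{g^+}\ge1/T$. For $g_0$, note that $h_{g_0}/h_\phi$ is bounded on $\R$ and is $O(N^{7/16})$ on all of $\Sigma$.

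Smoothing by $\phi_{T_1}$ changes the cutoff only within $1/T_1$ of its endpoints. By \eqref{eq:Count} this affects $O(N)$ values of $n$, and it changes the main term by $O(N)$. Hence \eqref{eq:Key} gives, for some constant $C_1$,
$$ \sum_{L-1<\ell(n)\le L}a(n)=C_1(e^L-e^{L-1})+O\big(e^{(\frac{10}{19}+\ep)L}\big). $$
Summing over $L,L-1,L-2,\dots$ we find
$$ \sum_{\ell(n)\le\log x}a(n)=C_1x+O(x^{\frac{10}{19}+\ep}). $$
Proposition \ref{prop:Mass} and partial summation now yield
$$ \Psi_\Gamma(x)=\tfrac12CC_1x^2+O(x^{\frac{29}{19}+\ep}), $$
and $CC_1=1$ by \eqref{eq:Sarnak}. The classes with $w(\gamma)>1$ lie on finitely many closed geodesics. Together with the imprimitive classes they contribute $O(x^{1+\ep})$. One more partial summation gives the formula for $\pi_\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Short}]
Let $T=x^{2/3-\eta/2}$. For $\log x\le L\le\log2x$ we have $N\asymp x^{1/2}$ and $NH\asymp N^{2/3+\eta}$. Apply Proposition \ref{prop:Large} with $V=N^\eta$ and $j\ge4/\eta$. For some $\delta>0$ it gives $W(g)\ll NHx^{-\delta}$ for every $g$ adapted to $(L,T)$.

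The interval $J=(\log x,\log(x+y)]$ has length $\asymp y/x\ge x^{\eta/2}/T$. Use a smooth partition of unity at scale $1/T$. Outside $O(1/T)$-neighbourhoods of the endpoints, it writes $x^{-1}e^{r}\mathbf 1_J(r)$, for $r>0$, as a sum of $O(Ty/x)$ adapted functions. The neighbourhoods of the endpoints are controlled by \eqref{eq:Count}. By Proposition \ref{prop:Mass} and $CC_1=1$,
$$ \Psi_\Gamma(x+y)-\Psi_\Gamma(x)=\int_Je^{2r}dr+O\big(x^{1-\delta}y+x^{2+\ep}T^{-1}+x^{1+\ep}\big). $$
The integral equals $xy+y^2/2$, and $x^2/T\le x^{1-\eta/2}y$. The theorem follows.
\end{proof}

\end{document}
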